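# Corson compactness is not an isomorphic invariant of $C(K)$ under CH, and the sharp distortion is 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Argyros, Mercourakis and Negrepontis asked whether $K$ must be Corson compact when $C(K)$ is isomorphic to $C(L)$ and $L$ is Corson compact. We prove that the answer is affirmative if and only if $\omega_1$ is a caliber of Radon measures. It is therefore negative under the continuum hypothesis, and independent of ZFC. In ZFC, Corson compactness is preserved by positive embeddings and by embeddings of distortion less than $3$, and this constant is optimal. We also prove a structure theorem for embeddings of arbitrary distortion, which answers two further questions from the literature.

## 1. Introduction

Compact spaces are Hausdorff and scalars are real. An *embedding* is a linear isomorphism $T$ onto a subspace. Its *distortion* is $\|T\|\,\|T^{-1}\|$. Throughout, $\kappa$ is a regular uncountable cardinal.

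An indexed family of functions is *point-$(<\kappa)$* if at each point fewer than $\kappa$ of its members are nonzero. A compact space is *$\kappa$-Corson* if its points are separated by such a family of continuous functions. The case $\kappa=\omega_1$ gives the *Corson compacta*.

**Problem.** Suppose that $C(K)$ is isomorphic to $C(L)$ and $L$ is Corson compact. Is $K$ Corson compact?

The problem appears in Negrepontis [Ne, 6.45] and in Argyros–Mercourakis–Negrepontis [AMN, 3.9]. It is Question 1 in Koszmider's list [Ko]. It is recorded as open in [Ro] and in [MPZ, §13], where it is also posed for $\kappa$-Corson compacta.

The cardinal $\kappa$ is a *caliber of Radon measures* if, whenever $(E_\alpha)_{\alpha<\kappa}$ are Borel sets of positive measure for a Radon probability on a compact space, some point lies in $E_\alpha$ for $\kappa$ many $\alpha$. Under MA+¬CH, $\omega_1$ is such a caliber (see [KvM]). Under CH it is not: enumerate $[0,1]=\{t_\xi:\xi<\omega_1\}$ injectively and take $E_\alpha=\{t_\xi:\xi\ge\alpha\}$.

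### Previous results

The answer was known to be affirmative in the following cases.

* MA+¬CH holds [AMN]. More generally, the $\kappa$-Corson version holds, even for embeddings, if $\kappa$ is a caliber of Radon measures [MPZ, §§12–13].
* There is an embedding $C(K)\to C(L)$ of distortion less than $2$. Jarosz [Ja] proved that $K$ is then a continuous image of a closed subset of $L$.
* $K$ satisfies an additional measure-theoretic hypothesis, for example if it is Rosenthal compact (Marciszewski–Plebanek [MP]).
* $K$ is homogeneous (Plebanek [P2]). Plebanek also treated positive embeddings for homogeneous $K$, and left general positive embeddings open [P1].

### New results

**Theorem A.** *The following are equivalent.*

1. *$\kappa$ is a caliber of Radon measures.*
2. *If $C(K)$ embeds into $C(L)$ and $L$ is $\kappa$-Corson, then $K$ is $\kappa$-Corson.*
3. *If $C(K)$ is isomorphic to $C(L)$ and $L$ is $\kappa$-Corson, then $K$ is $\kappa$-Corson.*

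*If (1) fails, there is a counterexample to (3) in which $K$ and $L$ are zero-dimensional of weight $\kappa$, and $C(K)$ embeds onto a hyperplane of $C(L)$ with distortion $3$.*

The new implication is (3)⇒(1). In particular, **the Problem has a negative answer under CH and is independent of ZFC.** All the remaining results hold in ZFC.

**Theorem B.** *Let $L$ be $\kappa$-Corson and let $T:C(K)\to C(L)$ be an embedding. If $T$ is positive, or has distortion less than $3$, then $K$ is $\kappa$-Corson.*

This settles the case left open in [P1]. By Theorem A, the constant $3$ is optimal whenever any counterexample exists.

Write $\operatorname{ci}(L)$ for the class of continuous images of closed subsets of $L$.

**Theorem C.** *Let $T:C(K)\to C(L)$ be an embedding of distortion $D$, and let $n=\lfloor D\rfloor$. There are closed sets*
$$\emptyset=K_0\subseteq K_1\subseteq\dots\subseteq K_n=K$$
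*such that $K_1\in\operatorname{ci}(L)$, and every point of $K_j\setminus K_{j-1}$ has a compact neighbourhood in $K_j$ that belongs to $\operatorname{ci}(L)$.*

For $D<2$ this is Jarosz's theorem. Plebanek obtained a finite filtration of this kind for positive embeddings [P1]. For surjective isomorphisms he obtained a $\pi$-base of $K$ with closures in $\operatorname{ci}(L)$ [P2]. Theorem C needs neither positivity nor surjectivity.

A compact space is *NY compact* if it embeds into a $\sigma$-product of metrizable compacta.

**Corollary D.** *Suppose that $C(K)$ embeds into $C(L)$.*

1. *If $K=\{0,1\}^\tau$ or $K=[0,1]^\tau$, with $\tau$ infinite, then $L$ maps continuously onto $[0,1]^\tau$. In particular, $C(\{0,1\}^{\omega_1})$ does not embed into $C(L)$ for any Corson compact $L$.*
2. *If $L$ is NY compact, then so is $K$.*

The last assertion of (1) was known under MA+¬CH and under $2^{\omega_1}>\mathfrak c$. Whether it holds in ZFC was asked in [P2, §3]. Part (2) answers a question from [MPZ, §13].

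### Method

The starting point is the idea of Candido's paper [Ca], which builds on [P2]. For an embedding $T$, every point of $K$ is an atom of some measure $T^*\delta_y$, while each $y$ accounts for only a few points. Candido counts these atoms to compare $|K|$ with $|L|$. We instead study the topology of the *atom relation*
$$\operatorname{At}(T)=\{(x,y)\in K\times L:\ (T^*\delta_y)(\{x\})\ne0\}.$$
Its compact subsets inherit Corson compactness from $L$. Below distortion $3$, one such subset projects onto $K$. At distortion $3$ the atoms can be cancelled in the limit, and the counterexample is built on this cancellation. Minimizing the mass that lies off the atom gives Theorem C.

## 2. Preliminaries

The space $M(K)=C(K)^*$ of signed Radon measures carries the weak\* topology. Given a bounded operator $T:C(K)\to C(L)$, put $\nu_y=T^*\delta_y$. The map $y\mapsto\nu_y$ is continuous and norm bounded. Embeddings of distortion $D$ are normalized so that
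$$\|f\|\le\|Tf\|\le D\|f\|.$$
By the Hahn–Banach theorem, for each $x\in K$ there is then $\mu\in M(L)$ with $\|\mu\|\le1$ and $T^*\mu=\delta_x$.

We use three known facts.

**(F1)** Closed subspaces and continuous images of $\kappa$-Corson compacta are $\kappa$-Corson. For images this is classical when $\kappa=\omega_1$. It is due to Bell and Marciszewski for successor $\kappa$, and to Bonnet, Kubiś and Todorčević for regular $\kappa$. See [MPZ] for a proof.

**(F2)** For open $U$, $|\nu|(U)$ is the supremum of $\nu(g)$ over continuous $g$ with $\|g\|\le1$ and compact support in $U$. In particular, $\nu\mapsto|\nu|(U)$ is lower semicontinuous (lsc).

**(F3)** Integration against a positive Radon measure commutes with suprema of uniformly bounded, upward directed families of lsc functions. If $h\ge0$ is bounded and lsc, then $\mu\mapsto\int h\,d|\mu|$ is lsc.

Write $\operatorname{coz}u=\{u\neq0\}$. The next lemma is a form of the familiar hereditary metalindelöf property of Corson compacta.

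**Lemma 2.1.** *Let $L$ be $\kappa$-Corson and let $\mathcal U$ be a family of open subsets of $L$. There is a point-$(<\kappa)$ family $(u_a)$ in $C(L)$ such that each $\operatorname{coz}u_a$ lies in a member of $\mathcal U$, and $\bigcup_a\operatorname{coz}u_a=\bigcup\mathcal U$.*

*Proof.* Let $W=\bigcup\mathcal U$. We first find a point-$(<\kappa)$ family $(v_\gamma)$ whose cozero sets have union $W$. If $W=L$, take the constant $1$. Otherwise collapse $L\setminus W$ to a point $*$. By (F1), the quotient has a separating point-$(<\kappa)$ family. Subtract from each member its value at $*$, which changes fewer than $\kappa$ members, and compose with the quotient map.

Each $\operatorname{coz}v_\gamma$ is $\sigma$-compact. It is therefore covered by countably many cozero sets $\operatorname{coz}w_{\gamma,k}$, each contained in a member of $\mathcal U$. The products $v_\gamma w_{\gamma,k}$ form the required family. ∎

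## 3. The atom relation and Theorem B

A finite-to-one preimage of a Corson compactum need not be Corson, as the double arrow space shows. Counting atoms is therefore not enough. We use the measures themselves to separate their atoms.

**Proposition 3.1.** *Let $L$ be $\kappa$-Corson and let $T:C(K)\to C(L)$ be any bounded operator. Then every compact subset of $\operatorname{At}(T)$ is $\kappa$-Corson.*

*Proof.* Let $\Delta$ be the diagonal of $K^2$, and put
$$\Phi=\{\varphi\in C(K^2):\|\varphi\|\le1,\ \varphi|_\Delta=0\}.$$
Let $\pi_y=\nu_y\otimes\nu_y$ be the Radon product measure. The function $y\mapsto\pi_y(\varphi)$ is continuous for every $\varphi\in C(K^2)$. This is clear for $\varphi=f\otimes g$, and follows in general by uniform approximation. By (F2),
$$\theta(y):=|\pi_y|(K^2\setminus\Delta)=\sup_{\varphi\in\Phi}\pi_y(\varphi).$$

For each rational $t$, apply Lemma 2.1 to the open sets $\{y:\pi_y(\varphi)>t\}$, $\varphi\in\Phi$. Combining these countably many families, we obtain a point-$(<\kappa)$ family $(u_a)$ in $C(L)$ and functions $\varphi_a\in\Phi$ such that
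$$\theta(y)=\sup\{\pi_y(\varphi_a):u_a(y)\ne0\}\qquad(y\in L).\tag{3.1}$$
For each $a$, the set $\{\varphi_a(x,\cdot):x\in K\}$ is norm compact in $C(K)$. Let $\mathcal D_a$ be a countable dense subset of it.

Suppose that $x\ne x'$ are atoms of $\nu_y$. If $\varphi\in\Phi$ and $\varphi(x,x')=0$, then
$$\pi_y(\varphi)\le\theta(y)-|\nu_y(\{x\})\,\nu_y(\{x'\})|.$$
By (3.1), there is consequently an $a$ with $u_a(y)\ne0$ and $\varphi_a(x,x')\ne0$. Since $\varphi_a(x,x)=0$, some $f\in\mathcal D_a$ satisfies $f(x)\ne f(x')$.

Let $(g_\gamma)$ be a separating point-$(<\kappa)$ family in $C(L)$. The functions
$$(x,y)\mapsto g_\gamma(y),\qquad (x,y)\mapsto u_a(y)f(x)\quad(f\in\mathcal D_a)$$
form a point-$(<\kappa)$ family in $C(K\times L)$. Those of the first kind separate pairs with different second coordinates. Those of the second kind separate distinct points of $\operatorname{At}(T)$ with the same second coordinate. ∎

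**Proof of Theorem B.** Put $c=1$ if $T$ is positive, and $c=(3-D)/2>0$ otherwise. For $x\in K$, let $\mathcal F_x$ be the set of continuous $f:K\to[0,1]$ that equal $1$ on a neighbourhood of $x$.

We claim that for each $g\in\mathcal F_x$ there are $y\in L$ and $\sigma\in\{-1,1\}$ such that
$$\sigma Tf(y)\ge c\quad\text{whenever } f\in C(K),\ g\le f\le1.\tag{3.2}$$
If $T$ is positive, take $\sigma=1$ and $y$ with $Tg(y)\ge1$. In the other case we use a test function in the spirit of Gordon [Go]. Since $\|1+2g\|=3$, there are $y$ and $\sigma$ with $\sigma T(1+2g)(y)\ge3$. If $g\le f\le1$, then $\|1+2g-2f\|\le1$, so
$$2\sigma Tf(y)=\sigma T(1+2g)(y)-\sigma T(1+2g-2f)(y)\ge3-D.$$
This proves the claim.

Define
$$\widetilde R=\{(x,y,\sigma)\in K\times L\times\{-1,1\}:\ \sigma Tf(y)\ge c\text{ for all }f\in\mathcal F_x\}.$$
This set is closed, since for fixed $f$ the conditions $f\in\mathcal F_x$ and $\sigma Tf(y)<c$ are open. The family $\mathcal F_x$ is closed under finite minima. Hence (3.2) and the compactness of $L\times\{-1,1\}$ show that $\widetilde R$ projects onto $K$.

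If $(x,y,\sigma)\in\widetilde R$, regularity of $\nu_y$ gives $\sigma\nu_y(\{x\})\ge c$. Thus the projection of $\widetilde R$ to $K\times L$ is a compact subset of $\operatorname{At}(T)$ that maps onto $K$. Proposition 3.1 and (F1) finish the proof. ∎

## 4. The counterexample and Theorem A

We identify a power set $\mathcal P(\Gamma)$ with the compact space $\{0,1\}^\Gamma$. The following lemma is a version of the standard construction of Corson compacta from measurable sets (cf. [AMN], [KvM]).

**Lemma 4.1.** *Suppose that $\kappa$ is not a caliber of Radon measures. For every $n\ge1$ there are a compact $Z_n\subseteq\mathcal P(\kappa)$, consisting of sets of size less than $\kappa$, and a Radon probability $\lambda_n$ on $Z_n$ such that*
$$\lambda_n\{z:\alpha\in z\}\ge1-1/n\qquad\text{for all }\alpha<\kappa.$$

*Proof.* Take a Radon probability $\lambda$ on a compact space $\Omega$ and sets $(E_\alpha)_{\alpha<\kappa}$ of positive measure such that each point lies in fewer than $\kappa$ of them. By inner regularity, and after passing to a subfamily of size $\kappa$, we may assume that the sets are compact and have measure at least some $\varepsilon>0$.

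Choose $m\ge1$ with $(1-\varepsilon)^m\le1/n$. Replace $(\Omega,\lambda)$ by its $m$-th Radon power, and $E_\alpha$ by the set of tuples having at least one coordinate in $E_\alpha$. The new sets are compact and have measure at least $1-1/n$. Each point still lies in fewer than $\kappa$ of them.

Put
$$Z_n=\Big\{z\subseteq\kappa:\bigcap_{\alpha\in z}E_\alpha\ne\emptyset\Big\},$$
where the empty intersection is $\Omega$. All members of $Z_n$ have size less than $\kappa$. By compactness, $z\in Z_n$ if and only if all finite subsets of $z$ are in $Z_n$, so $Z_n$ is closed.

Define $e:\Omega\to Z_n$ by $e(t)=\{\alpha:t\in E_\alpha\}$. For $f\in C(Z_n)$, the function $f\circ e$ is a uniform limit of polynomials in the indicators $1_{E_\alpha}$, so it is Borel. The functional $f\mapsto\int f\circ e\,d\lambda$ defines the required $\lambda_n$. ∎

Assume now that $\kappa$ is not a caliber of Radon measures. We will add isolated points $p_i$ to a $\kappa$-Corson compactum $H$. Their closure will be a ladder system space, which is not $\kappa$-Corson. However, evaluation at $p_i$ will be asymptotically equal to integration against a probability $\rho_i$ on $H$.

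### The construction

Let $S=\{\alpha<\kappa:\operatorname{cf}\alpha=\omega\}$, a stationary subset of $\kappa$. For each $\alpha\in S$, fix a strictly increasing sequence $(\alpha_n)_{n\ge1}$ with supremum $\alpha$. Put
$$I=\kappa\times\{1,2,\dots\},\qquad A_\alpha=\{(\alpha_n,n):n\ge1\},\qquad S_i=\{\alpha\in S:i\in A_\alpha\}\quad(i\in I).$$
For $\alpha\ne\beta$, the set $A_\alpha\cap A_\beta$ is finite.

Let $I'=\{i':i\in I\}$ be a copy of $I$, and let $\Gamma$ be the disjoint union of $S$, $I$ and $I'$. For $i=(\xi,n)\in I$, define
$$H_i=\big\{\{i\}\cup(z\cap S_i):z\in Z_n\big\}\subseteq\mathcal P(\Gamma),\qquad p_i=\{i'\}\cup S_i\in\mathcal P(\Gamma).$$
The set $H_i$ is a continuous image of $Z_n$. Let $\rho_i$ be the image of $\lambda_n$ on $H_i$. Finally, put
$$H=\{\emptyset\}\cup\big\{\{\alpha\}:\alpha\in S\big\}\cup\bigcup_{i\in I}H_i,\qquad K=H\cup\{p_i:i\in I\}.$$

**Step 1. $K$ and $H$ are compact, and $H$ is $\kappa$-Corson.**

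Let $x$ be in the closure of $K$.

* If $i\in x$ for some $i\in I$, then $x\in H_i$, because the members of $K$ containing $i$ form the compact set $H_i$.
* If $i'\in x$ for some $i\in I$, then similarly $x=p_i$.
* If $x$ contains distinct $\alpha,\beta\in S$, then $x$ belongs to the compact set $\bigcup_{i\in A_\alpha\cap A_\beta}(H_i\cup\{p_i\})$, because this set includes every member of $K$ containing both $\alpha$ and $\beta$.

In the remaining cases $x=\emptyset$ or $x=\{\alpha\}$ with $\alpha\in S$. Thus $K$ is closed.

The coordinate $i'$ shows that $p_i$ is isolated in $K$ and does not belong to $H$. So $H$ is closed too. Its members have size less than $\kappa$, so the coordinate functions show that $H$ is $\kappa$-Corson.

**Step 2. $K$ is not $\kappa$-Corson.**

Suppose that $(f_\gamma)$ is a separating point-$(<\kappa)$ family in $C(K)$. After subtracting constants from fewer than $\kappa$ members, we may assume that $f_\gamma(\emptyset)=0$ for all $\gamma$. For $\alpha\in S$, choose $\gamma(\alpha)$ with $f_{\gamma(\alpha)}(\{\alpha\})\ne0$.

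Every neighbourhood of $\emptyset$ contains all but finitely many of the points $\{\alpha\}$. Hence each $f_\gamma$ is nonzero at only countably many of them, and $\alpha\mapsto\gamma(\alpha)$ is countable-to-one.

Since the sets $A_\alpha$ are almost disjoint, $p_{(\alpha_n,n)}\to\{\alpha\}$ coordinatewise as $n\to\infty$. Choose $n(\alpha)$ such that $f_{\gamma(\alpha)}$ is nonzero at $p_{(\alpha_{n(\alpha)},n(\alpha))}$. By Fodor's lemma, the pair $(\alpha_{n(\alpha)},n(\alpha))$ has a constant value $i$ on a stationary set of $\alpha$. Then $f_\gamma(p_i)\ne0$ for $\kappa$ many $\gamma$, a contradiction.

**Step 3. For $f\in C(K)$, put $d_i(f)=f(p_i)-\int f\,d\rho_i$. Then $d(f)=(d_i(f))_{i\in I}$ belongs to $c_0(I)$.**

The operator $d:C(K)\to\ell_\infty(I)$ has norm at most $2$. For finite $s\subseteq\Gamma$, let $\chi_s$ be the indicator of $\{x\in K:s\subseteq x\}$. These functions span a dense subspace of $C(K)$ by the Stone–Weierstrass theorem, so it suffices to consider them.

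We have $d(\chi_\emptyset)=0$. In general, $d_i(\chi_s)=0$ unless $s\subseteq\{i,i'\}\cup S_i$. If $s$ meets $I\cup I'$, or contains two elements of $S$, this inclusion holds for only finitely many $i$.

It remains to treat $s=\{\alpha\}$ with $\alpha\in S$. Then $d_i(\chi_s)=0$ for $i\notin A_\alpha$. For $i=(\alpha_n,n)$,
$$0\le d_i(\chi_s)=1-\lambda_n\{z:\alpha\in z\}\le1/n.$$
Thus $d(\chi_s)\in c_0(I)$ in every case.

**Step 4. $C(K)$ is isomorphic to $C(L)$ for a $\kappa$-Corson compactum $L$.**

Define
$$J:C(K)\to C(H)\oplus_\infty c_0(I),\qquad Jf=\big(f|_H,\ \tfrac12d(f)\big).$$
Clearly $\|Jf\|\le\|f\|$. Since $\rho_i$ is a probability on $H$,
$$|f(p_i)|\le|d_i(f)|+\|f|_H\|\le3\|Jf\|.$$
Hence $\|f\|\le3\|Jf\|$, and $J$ has closed range. The range contains $J1_{\{p_i\}}=(0,\frac12e_i)$ for every unit vector $e_i$, so it contains $\{0\}\oplus c_0(I)$. By the Tietze theorem it also projects onto $C(H)$. Therefore $J$ is surjective.

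Let $\widehat I$ be the one-point compactification of the discrete set $I$, and let $L$ be the disjoint union of $H$ and $\widehat I$. Then $L$ is $\kappa$-Corson and
$$C(L)=C(H)\oplus_\infty C(\widehat I).$$
The space $c_0(I)$ is a hyperplane of $C(\widehat I)$ and is isomorphic to $C(\widehat I)$. Thus $C(K)$ is isomorphic to $C(L)$. Moreover, $J$ embeds $C(K)$ onto a hyperplane of $C(L)$ with distortion at most $3$. By Step 2 and Theorem B, the distortion is exactly $3$. Both $K$ and $L$ are zero-dimensional of weight $\kappa$.

**Proof of Theorem A.** Steps 1–4 prove (3)⇒(1) and the final assertion. The implication (2)⇒(3) is trivial.

For completeness, we recall the known proof of (1)⇒(2). Take a separating point-$(<\kappa)$ family in $C(L)$. Its finite products, together with $1$, form a point-$(<\kappa)$ family $\mathcal G$ with dense linear span. If $\mu\in M(L)$ and $\mu(g)\ne0$, then $|\mu|(\operatorname{coz}g)>0$. By (1), this happens for fewer than $\kappa$ members $g$ of $\mathcal G$. So the unit ball of $M(L)$ is $\kappa$-Corson. Its image under $T^*$ contains the copy $\{\delta_x:x\in K\}$ of $K$, and (F1) applies. ∎

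The optimality of $3$ concerns embeddings. We do not determine the best constant for surjective isomorphisms.

## 5. Embeddings of arbitrary distortion

We first show that carrying a dominant atom is a closed condition.

**Lemma 5.1.** *Let $T:C(K)\to C(L)$ be bounded, let $V\subseteq K$ be open, let $F\subseteq V$ be compact, and let $c>0$. Then*
$$R=\{(x,y)\in F\times L:\ |\nu_y|(\{x\})-|\nu_y|(V\setminus\{x\})\ge c\}$$
*is compact, and its projection to $L$ is injective.*

*Proof.* For $x\in V$, let $\mathcal G_x$ be the set of $f\in C(K)$ such that $\|f\|\le1$, $f=0$ off $V$, and $f=1$ near $x$. For every $\nu\in M(K)$,
$$\nu(\{x\})-|\nu|(V\setminus\{x\})=\inf_{f\in\mathcal G_x}\nu(f).\tag{5.1}$$
The inequality $\le$ is immediate. For the converse, fix $\eta>0$. By (F2), choose $g$ with $\|g\|\le1$, compact support in $V\setminus\{x\}$, and $\nu(g)<-|\nu|(V\setminus\{x\})+\eta$. Choose an open $W$ with $x\in W\subseteq V\setminus\operatorname{supp}g$ and $|\nu|(W\setminus\{x\})<\eta$. Take a continuous $h:K\to[0,1]$ that is $1$ near $x$ and $0$ off $W$. Then $g+h\in\mathcal G_x$, and $\nu(g+h)$ exceeds the left side of (5.1) by less than $2\eta$.

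By (5.1), $R$ is the union over $\sigma=\pm1$ of the sets
$$\{(x,y)\in F\times L:\sigma Tf(y)\ge c\text{ for all }f\in\mathcal G_x\}.$$
These sets are closed, since for fixed $f$ the condition $f\in\mathcal G_x$ is open in $x$.

If $(x,y)\in R$, then $x$ carries more than half of $|\nu_y|(V)$. So $y$ determines $x$. ∎

**Proof of Theorem C.** Let $B$ be the unit ball of $M(L)$ and put
$$Q=\{(x,\mu)\in K\times B:T^*\mu=\delta_x\}.$$
This set is compact and projects onto $K$. For open $U\subseteq K$, $\mu\in B$ and $x\in K$, define
$$m_\mu(U)=\int_L|\nu_y|(U)\,d|\mu|(y),\qquad\Psi(x,\mu)=m_\mu(K\setminus\{x\}).$$
By (F2) and (F3), $\mu\mapsto m_\mu(U)$ is lsc. Regularity of the measures $\nu_y$ and (F3) give
$$\Psi(x,\mu)=\sup\{m_\mu(K\setminus C):C\text{ a closed neighbourhood of }x\}.\tag{5.2}$$
It follows that $\Psi$ is jointly lsc on $K\times B$.

*The atoms cover $K$.* Let $(x,\mu)\in Q$ and let $C$ be a closed neighbourhood of $x$. Choose a continuous $f$ with $0\le f\le1_C$ and $f(x)=1$. Then
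$$1=\int\nu_y(f)\,d\mu(y)\le m_\mu(K)-m_\mu(K\setminus C).$$
By (5.2),
$$\int|\nu_y|(\{x\})\,d|\mu|(y)=m_\mu(K)-\Psi(x,\mu)\ge1.\tag{5.3}$$
The integrand is Borel, being a difference of bounded lsc functions. Inequality (5.3) is an integrated form of the covering lemma in [Ca] and [P2]. Since $m_\mu(K)\le D$, it also gives $\Psi\le D-1$ on $Q$.

*The filtration.* Put $\varepsilon=(D-1)/n$, so that $0\le\varepsilon<1$. For $1\le j\le n$, let
$$Q_j=\{(x,\mu)\in Q:\Psi(x,\mu)\le j\varepsilon\},$$
and let $K_j$ be the projection of $Q_j$ to $K$. These sets are compact and increasing, and $K_n=K$. Put $K_0=\emptyset$.

*Localization.* Fix $x_0\in K_j\setminus K_{j-1}$. We claim that there are an open set $V$ and a closed neighbourhood $N\subseteq V$ of $x_0$ such that
$$m_\mu(V\setminus\{x\})\le\varepsilon\quad\text{whenever }(x,\mu)\in Q_j\text{ and }x\in N.\tag{5.4}$$
For $j=1$, take $V=N=K$.

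Let $j\ge2$. For a closed neighbourhood $C$ of $x_0$, put
$$O_C=\{\mu\in B:m_\mu(K\setminus C)>(j-1)\varepsilon\}.$$
These sets are open and upward directed. Since $x_0\notin K_{j-1}$, (5.2) shows that they cover the compact fibre $\{\mu:(x_0,\mu)\in Q\}$. Hence a single $O_C$ contains this fibre.

The projection of $Q\setminus(K\times O_C)$ to $K$ is compact and omits $x_0$. Let $V=\operatorname{int}C$, and choose a closed neighbourhood $N\subseteq V$ of $x_0$ disjoint from that projection. If $(x,\mu)\in Q_j$ and $x\in N$, then $\mu\in O_C$, and
$$m_\mu(V\setminus\{x\})\le\Psi(x,\mu)-m_\mu(K\setminus C)\le\varepsilon.$$
This proves (5.4).

*Conclusion.* Put $F=N\cap K_j$. For $x\in F$, choose $\mu$ with $(x,\mu)\in Q_j$. By (5.3) and (5.4),
$$\int\big(|\nu_y|(\{x\})-|\nu_y|(V\setminus\{x\})\big)\,d|\mu|(y)\ge1-\varepsilon>0.$$
Since $\|\mu\|\le1$, the integrand is at least $1-\varepsilon$ at some $y$. Thus the set $R$ of Lemma 5.1, with $c=1-\varepsilon$, projects onto $F$. By that lemma, $R$ is homeomorphic to a closed subset of $L$. Hence $F\in\operatorname{ci}(L)$. For $j=1$ we have $F=K_1$. ∎

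**Proof of Corollary D.** Theorem C has the following consequence.

$(*)$ *Every nonempty closed $F\subseteq K$ has a nonempty relatively open subset whose closure belongs to $\operatorname{ci}(L)$.*

Indeed, take the least $j$ with $F\subseteq K_j$ and apply Theorem C at a point of $F\setminus K_{j-1}$. Then use that $\operatorname{ci}(L)$ is closed under taking closed subspaces.

(1) Every nonempty open subset of $K$ contains a copy of $K$, so $K\in\operatorname{ci}(L)$ by $(*)$. Since $K$ maps onto $[0,1]^\tau$, so does a closed subset of $L$. Extend this map coordinatewise to $L$ by the Tietze theorem. The last assertion follows from (F1), because $[0,1]^{\omega_1}$ is separable and nonmetrizable, hence not Corson.

(2) Call a space *M-scattered* if every nonempty subspace has a nonempty, relatively open, second countable subset. Avilés and Krupski proved that a compact space is NY compact if and only if it is Eberlein compact and M-scattered [AK, Theorem 3.4].

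Thus $L$ is Eberlein, and so is the unit ball $B$ of $M(L)$ [AL]. Continuous images of Eberlein compacta are Eberlein [BRW]. Since $K$ embeds into $T^*(B)$, it is Eberlein.

Let $A\subseteq K$ be nonempty. By $(*)$, there are a nonempty relatively open $U\subseteq\overline A$, a closed $L_0\subseteq L$, and a continuous surjection $q:L_0\to\overline U$. By Zorn's lemma, we may assume that no proper closed subset of $L_0$ maps onto $\overline U$.

Since $L$ is M-scattered, $L_0$ has a nonempty relatively open subset $W$ with metrizable closure. The set $O=\overline U\setminus q(L_0\setminus W)$ is nonempty and open in $\overline U$. It is contained in the metrizable compactum $q(\overline W)$. Hence $O\cap U$ is nonempty, second countable and open in $\overline A$, and so it meets $A$. Therefore $K$ is M-scattered, and it is NY compact. ∎

## References

[AL] D. Amir, J. Lindenstrauss, *The structure of weakly compact sets in Banach spaces*, Ann. of Math. 88 (1968), 35–46.

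[AMN] S. Argyros, S. Mercourakis, S. Negrepontis, *Functional-analytic properties of Corson-compact spaces*, Studia Math. 89 (1988), 197–229.

[AK] A. Avilés, M. Krupski, *On the class of NY compact spaces of finitely supported elements and related classes*, arXiv:2407.09090.

[BRW] Y. Benyamini, M. E. Rudin, M. Wage, *Continuous images of weakly compact subsets of Banach spaces*, Pacific J. Math. 70 (1977), 309–324.

[Ca] L. Candido, *On embeddings of $C_0(K)$ spaces into $C_0(L,X)$ spaces*, Studia Math. 232 (2016), 1–6; arXiv:1308.6555.

[Go] Y. Gordon, *On the distance coefficient between isomorphic function spaces*, Israel J. Math. 8 (1970), 391–397.

[Ja] K. Jarosz, *Into isomorphisms of spaces of continuous functions*, Proc. Amer. Math. Soc. 90 (1984), 373–377.

[Ko] P. Koszmider, *The interplay between compact spaces and the Banach spaces of their continuous functions*, in: Open Problems in Topology II, Elsevier, 2007.

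[KvM] K. Kunen, J. van Mill, *Measures on Corson compact spaces*, Fund. Math. 147 (1995), 61–72.

[MP] W. Marciszewski, G. Plebanek, *On Corson compacta and embeddings of $C(K)$ spaces*, Proc. Amer. Math. Soc. 138 (2010), 4281–4289.

[MPZ] W. Marciszewski, G. Plebanek, K. Zakrzewski, *Digging into the classes of $\kappa$-Corson compact spaces*, arXiv:2107.02513.

[Ne] S. Negrepontis, *Banach spaces and topology*, in: Handbook of Set-Theoretic Topology, North-Holland, 1984.

[P1] G. Plebanek, *On positive embeddings of $C(K)$ spaces*, Studia Math. 216 (2013), 179–192; arXiv:1302.4360.

[P2] G. Plebanek, *On isomorphisms of Banach spaces of continuous functions*, Israel J. Math. 209 (2015), 1–13; arXiv:1302.3211.

[Ro] J. Rondoš, *On isomorphisms of $\mathcal C(K)$ spaces and cardinal invariants of derivatives of $K$*, arXiv:2305.06770.
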